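\documentclass[onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}
\newtheorem{corr}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}
\newcommand{\E}{\mathrm{E}}
\newcommand{\Eb}{\overline{\mathrm{E}}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bX}{\boldsymbol{X}}
\newcommand{\bY}{\boldsymbol{Y}}
\newcommand{\bH}{\boldsymbol{H}}
\newcommand{\bZ}{\boldsymbol{Z}}
\newcommand{\bT}{\boldsymbol{T}}

\begin{document}
\title{Distributed MIMO receiver with local antennas:\\ A tight upper bound and the capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a multi-antenna transmitter whose signal is received by several agents, each connected to the destination by a lossless link of finite capacity. The destination also has antennas of its own. For such networks, CEO compression was known to be optimal under two restrictions: the codebook is Gaussian, and the agents do not know it. We prove an upper bound that needs neither restriction. It equals the CEO rate whenever the link capacities exceed an explicit finite threshold, provided that the local antennas see every direction that the agents see. The channel may be constant or may have bounded fast fading. In particular, compress-and-forward achieves the capacity of every scalar Gaussian primitive relay channel with a nonzero direct gain, once the relay link is large enough. It does so for every link capacity if the relay SNR is at least $1$ and the direct SNR is at least $150$ times larger. For one agent and a constant channel, the condition on the local antennas is also necessary.
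\end{abstract}

\section{Introduction}
This paper concerns the network of Sanderovich, Shamai and Steinberg \cite{SSS}. A transmitter with $t$ antennas is heard by $r$ agents, which describe their observations to a destination over links of capacities $C_1,\dots,C_r$. We let the destination have local antennas as well. In the language of \cite{SSS}, these are agents with unlimited links.

The achievable rate in \cite{SSS} uses Gaussian quantization and binning, as in the CEO problem. The upper bound there assumes a Gaussian codebook and a nomadic transmitter, meaning that the agents do not know the codebook \cite{SSSK}. It was shown to be tight in the limits of infinite power and of infinitely many transmit antennas. Estella Aguerri, Zaidi, Caire and Shamai \cite{AZCS} later found the exact nomadic capacity region under Gaussian signalling. Both assumptions matter. Binary signalling can beat Gaussian signalling \cite{SSSK}, and finding the best nomadic input is listed as an open problem in \cite{ZAS}.

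Without the two assumptions, the case $t=r=1$ is already the Gaussian primitive relay channel \cite{CEG,Cover}. Wu, Barnes and \"Ozg\"ur \cite{WBO} proved that no finite link attains the rate of an unlimited link. Their bound was derived again by optimal transport \cite{BWO} and by single-letter methods \cite{EGN}. It was extended to two agents in \cite{WOPS}, and the recent bound of G\"und\"uz, Liu and Liu \cite{GLL} coincides with that extension for Gaussian channels. These bounds leave a gap to the known achievable rates. Compress-and-forward is known to be optimal for certain deterministic \cite{Kim} and modulo-sum \cite{ARY} relay channels. We know of no earlier proof of its optimality for a Gaussian relay with independent noises and a finite, nonzero link.

Our main result, Proposition \ref{prop:cap}, gives an explicit condition under which the CEO rate is the capacity. The converse covers every codebook and every form of processing at the agents, including decoding. Under this condition, therefore, nomadic operation and Gaussian signalling cost nothing. The result does not cover unbounded (Rayleigh) gains. When there are no local antennas, it gives the capacity only up to an additive gap (Corollary \ref{corr:finite}).

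The proof interpolates between channels, using the relation between mutual information and minimum mean-square error (MMSE) \cite{GSV,PV}. Revealing a vector through Gaussian observations of growing strength is the idea behind stochastic localization \cite{Eldan}. One monotonicity property that we use is a relative of the single-crossing property in \cite{GWSV}. The new ingredients are the interpolation path, which refines the agents' messages while it degrades the local antennas, and the identity (\ref{eq:cross}), which makes the only harmful term along this path a product of two deviations from the Gaussian case.

Section \ref{sec:model} defines the model and Section \ref{sec:ceo} recalls the achievable rate. Section \ref{sec:upper} contains the upper bound and the capacity result, and Section \ref{sec:num} evaluates it for one relay. Section \ref{sec:dec} shows that decoding at the agent is strictly better when the local antennas miss a direction. Section \ref{sec:conc} concludes, and the longer proofs are in the appendices.

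\section{Setting and Model Definition}\label{sec:model}
Boldface letters denote sequences of length $n$, and ${}^*$ is the conjugate transpose. Rates are in nats unless stated otherwise. For a quantity $a(k)$ defined in each time slot we write $\Eb[a]=\frac1n\sum_{k=1}^n\E[a(k)]$, and we usually omit $k$.

The transmitter sends $X\in\mathbb{C}^t$, subject to $\Eb[XX^*]\preceq Q$ with $Q\succ0$. The channel outputs are
\begin{equation}
Y_i=H_iX+N_i,\qquad i=0,1,\dots,r .
\end{equation}
The noise entries are independent $\mathcal{CN}(0,1)$ variables. The matrix $H_0$ describes the local antennas. For $i\ge1$, the row vector $H_i$ describes agent $i$ and is not almost surely zero. The state $H=(H_0,\dots,H_r)$ is bounded and i.i.d.\ over time, which includes a constant channel. The agents and the destination know $\bH$, and the transmitter does not.

Agent $i$ sends a function $V_i$ of $(\bY_i,\bH)$ that takes at most $e^{nC_i}$ values, where $C_i>0$. The destination decodes from $(V_1,\dots,V_r,\bY_0,\bH)$. The capacity $\mathcal{C}$ is the supremum of the rates achievable with vanishing average error probability. The agents may know the codebook. Our converse uses only that $\bX$ is independent of $\bH$ and of the noises, so it applies to random codebooks hidden from the agents as well.

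We put $h_i=H_iQ^{1/2}$ and rescale $X$, so that $Y_i=h_iX+N_i$ and $\Eb[XX^*]\preceq I$. For the converse we may assume
\begin{equation}\label{eq:norm}
\Eb[XX^*]=I .
\end{equation}
Indeed, for $n\ge t$ we can center $\bX$ and add a deterministic sequence that supplies the missing second moment. Every receiver can undo this shift.

Let $G=h_0^*h_0$. Define $\varphi\in[0,1)$ as the largest number for which
\begin{equation}\label{eq:phi}
G\succeq\varphi\Big(I+G+\sum_{i=1}^rh_i^*h_i\Big)\quad\text{almost surely,}
\end{equation}
and put
\begin{equation}
\rho_i=\operatorname*{ess\,sup}\,h_i(I+G)^{-1}h_i^*,\qquad L=4+\ln(1/\varphi).
\end{equation}
For a constant channel, $\varphi>0$ exactly when $H_0$ has full column rank.

\section{CEO Based Scheme}\label{sec:ceo}
Let $q=(q_1,\dots,q_r)$ be bounded nonnegative functions of $H$. For $\cS\subseteq\{1,\dots,r\}$ define
\begin{gather}
M_\cS=\Big(I+G+\sum_{i\in\cS}(1-e^{-q_i})h_i^*h_i\Big)^{-1},\qquad f_\cS(q)=\ln\det M_\cS^{-1},\\
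R_\cS(q)=\E[f_\cS(q)]+\sum_{i\notin\cS}\big(C_i-\E[q_i]\big).
\end{gather}

\begin{prop}[\cite{SSS}]\label{prop:ach}
A nomadic transmitter with a Gaussian codebook achieves every rate below
\begin{equation}
R_{CEO}=\sup_q\min_\cS R_\cS(q).
\end{equation}
\end{prop}
This is \cite[Propositions 5 and 6]{SSS}, with the links of the local antennas taken to infinity. Agent $i$ uses the test channel $U_i=Y_i+D_i$, where $D_i$ is Gaussian with variance $1/(e^{q_i}-1)$.

The function $f_\cS$ is concave in $q$. For $i\in\cS$ its slope is
\begin{equation}
\lambda_i^\cS=\frac{\partial f_\cS}{\partial q_i}=e^{-q_i}h_iM_\cS h_i^* .
\end{equation}

\section{Upper Bounds}\label{sec:upper}
\subsection{Cut-Set Bound with a Noise Penalty}
We start from the argument of \cite[Proposition 11]{SSS}, which does not need a nomadic transmitter.

\begin{lem}\label{lem:cut}
For codes of rate $R$ with vanishing error probability, and for every $\cS$,
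\begin{equation}
R\le\frac1nI(\bX;V_\cS,\bY_0|\bH)+\sum_{i\notin\cS}\Big(C_i-\frac1nI(\bY_i;V_i|\bX,\bH)\Big)+o(1).
\end{equation}
\end{lem}
\begin{proof}
By Fano's inequality, $nR\le I(\bX;V_1,\dots,V_r,\bY_0|\bH)+o(n)$. Split off the term $I(\bX;V_{\cS^c}|V_\cS,\bY_0,\bH)$. The entropy of $V_{\cS^c}$ is at most $n\sum_{i\notin\cS}C_i$. Given $(\bX,\bH)$, the variables $\bY_0,V_1,\dots,V_r$ are independent, and $V_i$ has entropy $I(\bY_i;V_i|\bX,\bH)$.
\end{proof}

\subsection{Upper Bound for Arbitrary Codebooks}
The next proposition takes the place of the entropy power inequality in \cite{SSS}. It says that wherever the slopes of $f_\cS$ are small, the tangent plane of this Gaussian expression bounds the information carried by any code. The proof is in Appendix \ref{app:main}.

\begin{prop}\label{prop:tan}
Let $\varphi>0$ and fix $q$. For every input satisfying (\ref{eq:norm}) and all maps at the agents, there are nonnegative functions $\hat q_i(k)$ of $\bH$ such that
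\begin{equation}\label{eq:qhat}
\Eb[\hat q_i]\le\frac1nI(\bY_i;V_i|\bX,\bH)
\end{equation}
and the following holds. For every $\cS$ with
\begin{equation}\label{eq:small}
\sum_{i\in\cS}\lambda_i^\cS\le\Lambda\triangleq\frac{\varphi^2}{35\,rL}\quad\text{almost surely,}
\end{equation}
we have
\begin{equation}\label{eq:tan}
\frac1nI(\bX;V_\cS,\bY_0|\bH)\le\Eb\Big[f_\cS(q)+\sum_{i\in\cS}\lambda_i^\cS(\hat q_i-q_i)\Big].
\end{equation}
\end{prop}

The point of tangency is supplied by the following lemma, proved in Appendix \ref{app:dual}. For a probability vector $\mu$ on the subsets $\cS$, write $\pi_i=\sum_{\cS\not\ni i}\mu_\cS$.

\begin{lem}\label{lem:dual}
Let $\varphi>0$. For every $\epsilon>0$ there are $\mu$ and $q$ such that
\begin{enumerate}
\item $\sum_\cS\mu_\cS R_\cS(q)\le R_{CEO}+\epsilon$;
\item $\sum_{\cS\ni i}\mu_\cS\lambda_i^\cS\le\pi_i$, with equality wherever $q_i>0$;
\item $\lambda_i^\cS\le\rho_ie^{-C_i}/\varphi$ almost surely, for all $\cS\ni i$.
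\end{enumerate}
\end{lem}

\subsection{The Capacity}
\begin{prop}\label{prop:cap}
Suppose that $\varphi>0$ and
\begin{equation}\label{eq:cond}
r\sum_{i=1}^r\rho_ie^{-C_i}\le\frac{\varphi^3}{35\,(4+\ln(1/\varphi))}.
\end{equation}
Then $\mathcal{C}=R_{CEO}$.
\end{prop}
\begin{proof}
Take $\mu$ and $q$ from Lemma \ref{lem:dual}. By item 3 and (\ref{eq:cond}), every $\cS$ satisfies (\ref{eq:small}). Insert (\ref{eq:qhat}) and (\ref{eq:tan}) into Lemma \ref{lem:cut}, and average over $\cS$ with the weights $\mu$:
\[
R\le\sum_\cS\mu_\cS R_\cS(q)+\sum_{i=1}^r\Eb\Big[\Big(\sum_{\cS\ni i}\mu_\cS\lambda_i^\cS-\pi_i\Big)(\hat q_i-q_i)\Big]+o(1).
\]
By item 2, the first factor inside $\Eb$ vanishes where $q_i>0$. Where $q_i=0$, it is nonpositive and the second factor is nonnegative. Hence $R\le R_{CEO}+\epsilon$. Proposition \ref{prop:ach} gives the matching lower bound.
\end{proof}

\begin{corr}\label{corr:finite}
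Suppose that the rows $h_{0,j}$ of $h_0$ belong to further agents, with finite links $C_j'$, and that the destination has no antennas. Let
\[
c'=\max_j\exp\big(\E\ln(1+|h_{0,j}|^2)-C_j'\big).
\]
If (\ref{eq:cond}) holds and $c'<1$, the capacity of this network lies between $R_{CEO}+t\ln(1-c')$ and $R_{CEO}$.
\end{corr}
\begin{proof}
Making these links unlimited gives the upper bound. For the lower bound, use the CEO scheme with parameter $C_j'-\E\ln(1+|h_{0,j}|^2)$ for the $j$th new agent. Adding such an agent to $\cS$ cannot increase $R_\cS$, so we may take all of them in $\cS$. Then $G$ is replaced by a matrix that is at least $(1-c')G$. This lowers each $f_\cS$ by at most $-t\ln(1-c')$.
\end{proof}

\begin{rem}
For $t=1$ the covariance constraint is the usual power constraint. For $t>1$, consider the constraint $\operatorname{trace}(Q)\le P$. Assume that $H_0^*H_0$ is uniformly positive definite, and that the covariance $Q^\circ$ which is optimal for unlimited links is nonsingular. Then the capacity is $\max_QR_{CEO}(Q)$ for all large enough $C_i$. Indeed, the rate with unlimited links is strictly concave in $Q$, and $R_{CEO}(Q^\circ)$ approaches its maximum as the links grow. Codes with a rate above $R_{CEO}(Q^\circ)$ must therefore have limiting covariances $Q$ close to $Q^\circ$. Apply Proposition \ref{prop:cap} to $(1+\epsilon)Q$ and let $\epsilon\to0$.
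\end{rem}

\subsection{Discussion}
A code that approaches capacity resembles a Gaussian input only up to the SNR at which it can be decoded. Refining the agents' messages would pass this SNR at once. The proof avoids this by weakening the local antennas during the refinement. At one particular speed of weakening, the harmful cross term cancels exactly for every input. This first part of the path also collects a penalty for any non-Gaussian behaviour of the code. The rest of the path runs at a lower SNR, where its errors are paid for by that penalty. This is why local antennas are needed. The constant $35$ has not been optimized.

\section{Numerical Example}\label{sec:num}
Let $t=r=1$, $H_1=1$ and $|H_0|^2=\gamma$, with power $P$. Then $\rho_1=P/(1+\gamma P)$ and $\varphi=\gamma P/(1+P+\gamma P)$. Equating the two terms of $R_{CEO}$ and substituting into (\ref{eq:cond}) gives the following.

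\begin{corr}\label{corr:relay}
The capacity of the Gaussian primitive relay channel is
\begin{equation}
\mathcal{C}=\ln\Big(1+\gamma P+P\,\frac{e^{C_1}-1}{e^{C_1}+\rho_1}\Big)
\end{equation}
in each of these cases:
\begin{enumerate}
\item $\gamma,P>0$ are arbitrary and $C_1\ge\ln(35L\rho_1/\varphi^3)$;
\item $\gamma=1$, $P\ge10$, and $C_1$ is at least $11$ bits;
\item $\gamma\ge150$, $P\ge1$, and $C_1$ is arbitrary.
\end{enumerate}
\end{corr}
In case 2, $\varphi\ge10/21$ and $\rho_1<1$, and the right side of (\ref{eq:cond}) exceeds $6.5\cdot10^{-4}>2^{-11}$. In case 3, $\varphi\ge150/152$, and the right side exceeds $0.0068>1/150>\rho_1$. One use of the complex channel is two uses of the real channel. The corollary therefore holds for real channels too, with all rates halved.

For $\gamma=150$, $P=1$ and a link of one bit, the relay adds exactly $\log_2(1+0.498\ldots/151)\approx0.00475$ bits to the direct link. The cut-set bound allows $0.00952$ bits. For $\gamma=1$ and $P\to\infty$, the bound of \cite{WBO,EGN}, in the closed form given in \cite{GLL}, has $\sqrt{1-e^{-q}}$ where $f_{\{1\}}$ has $1-e^{-q}$. For large links it thus accounts for half of the true gap to the rate of an unlimited link.

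\section{An Agent That Decodes}\label{sec:dec}
Some condition on the local antennas cannot be avoided. We show this with the combination of partial decoding and compression due to Cover and El Gamal \cite[Theorem 7]{CEG}.

\begin{prop}\label{prop:nec}
Let $r=1$, let the channel be constant, and let $q$ attain $R_{CEO}$. If $G\not\succeq e^{-q}h_1^*h_1$, then $\mathcal{C}>R_{CEO}$.
\end{prop}
\begin{proof}
At the optimum, $0<q<\infty$ and $R_{CEO}=I(X;U_1,Y_0)=C_1-q+I(X;Y_0)$, where $X\sim\mathcal{CN}(0,I)$. The hypothesis gives a unit vector $v$ with $v^*M_{\{1\}}v>v^*(I+h_1^*h_1)^{-1}v$. Write $X=\sqrt p\,vJ+X'$, with $J\sim\mathcal{CN}(0,1)$ and $X'$ independent and Gaussian. A linear Gaussian observation of $X$ with error covariance $M$ carries $-\ln(1-p\,v^*(I-M)v)$ nats about $J$. For small $p>0$ it follows that
\[
C_1>I(J;Y_1)>I(J;U_1,Y_0)\ge I(J;Y_0).
\]
The agent decodes the layer $J$ at rate $I(J;Y_1)$ and sends a bin index of rate $I(J;Y_1)-I(J;Y_0)$. The destination then decodes this layer too. The rest of the link carries the CEO scheme for $X'$. The total rate is
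\[
\min\{I(J;Y_1)+I(X;U_1,Y_0|J),\ C_1-q+I(X;Y_0)\}.
\]
The first term exceeds $R_{CEO}$ and the second equals it. After a small decrease of $q$, both exceed it.
\end{proof}

\begin{corr}
For one agent and a constant channel, $\mathcal{C}=R_{CEO}$ for all sufficiently large $C_1$ if and only if $H_1$ lies in the row space of $H_0$. Otherwise $\mathcal{C}>R_{CEO}$ for every finite $C_1>0$.
\end{corr}
\begin{proof}
If $H_1$ lies in the row space, projecting $X$ onto the range of $G$ changes no output. After this reduction $\varphi>0$, and Proposition \ref{prop:cap} applies. Otherwise the hypothesis of Proposition \ref{prop:nec} holds for every finite $q$.
\end{proof}

\section{Conclusion}\label{sec:conc}
With local antennas that see all transmit directions, and with links above an explicit threshold, Gaussian CEO compression achieves the capacity of the distributed MIMO receiver. No assumption on the codebook or on the agents is needed. For one agent and a constant channel, we determined exactly which channels have this property for large links. We have not found the exact capacity when all links are finite, when the gains are unbounded, or below the threshold (\ref{eq:cond}).

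\appendices
\section{Useful Definitions and Lemmas}
For $K\succeq0$, an \emph{observation of $U$ at level $K$} is $KU+W_K$, where $W_K\sim\mathcal{CN}(0,K)$ is independent noise. It is a sufficient statistic for $K^{1/2}U$ observed in unit noise. The sum of independent observations at levels $K_1$ and $K_2$ is an observation at level $K_1+K_2$, and it is sufficient for the pair.

\begin{lem}[\cite{GSV,PV}]\label{lem:immse}
Let $U$ have a finite second moment, and let $K(\tau)\succ0$ be continuously differentiable. Let $A$ be side information such that $(U,A)$ is independent of the noise. Then
\[
\frac{d}{d\tau}I(U;KU+W_K|A)=\E[\tilde U^*K'(\tau)\tilde U],\qquad\tilde U=U-\E[U|KU+W_K,A].
\]
The mutual information is continuous on $K\succeq0$.
\end{lem}

We apply this conditionally on $\bH$, with a level that depends on the slot through $H(k)$. For such a level $K$, let $\boldsymbol{O}_K$ collect the observations $KX+W_K$ of all $n$ slots. Given a weight matrix $M_0(H)\succ0$, define
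\[
e_K=\E[X-W_K|\boldsymbol{O}_K,\bH],\qquad\eta(K)=\Eb[e_K^*M_0e_K].
\]
This quantity vanishes for an i.i.d.\ $\mathcal{CN}(0,I)$ input. It measures how far from Gaussian the code looks at level $K$.

\begin{lem}\label{lem:eta}
If $K\preceq K'$ almost surely, then $\eta(K)\le\eta(K')$.
\end{lem}
\begin{proof}
Form $\boldsymbol{O}_{K'}$ by adding to $\boldsymbol{O}_K$ an independent observation at level $K'-K$. Since $X-W_{K'}=(I+K')X-O_{K'}$, sufficiency gives $e_{K'}=\E[X-W_{K'}|\boldsymbol{O}_K,\boldsymbol{O}_{K'},\bH]$. The added noise is centered and independent of $\boldsymbol{O}_K$, so $\E[e_{K'}|\boldsymbol{O}_K,\bH]=e_K$. Now use Jensen's inequality.
\end{proof}

\section{Proof of Proposition \ref{prop:tan}}\label{app:main}
All conditional expectations and independence statements below are also conditioned on $\bH$. Conditioning always involves all $n$ slots.

\subsection{Refining the agents' messages}
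For $\tau\ge0$ define, in each slot,
\[
c_i(\tau)=e^{-q_i-\tau},\qquad u_i(\tau)=e^{q_i}(e^\tau-1),\qquad Y_{i,\tau}=u_iY_i+\beta_i(u_i),
\]
where the $\beta_i$ are independent standard complex Brownian motions. Note that $u_i'=1/c_i$ and $c_i=1/(e^{q_i}+u_i)$. Put
\[
b_i=\E[N_i|\bX,V_i,\bY_{i,\tau}],\qquad\zeta_i=N_i-b_i,\qquad B_i=\E[|\zeta_i|^2|\bH],\qquad g_i=B_i-c_i .
\]
Given $\bX$, the $b_i$ are independent and centered, with variances $1-B_i$. Linear estimation gives $B_i\le1/(1+u_i)$. Hence
\[
\hat q_i\triangleq\int_0^\infty\Big(\frac1{1+u_i}-B_i\Big)\frac{d\tau}{c_i}\ge0 .
\]
By Lemma \ref{lem:immse}, $n\Eb[\hat q_i]=\lim_{\tau\to\infty}I(\bY_{i,\tau};V_i|\bX,\bH)$, which proves (\ref{eq:qhat}). The functions $\hat q_i$ do not depend on $\cS$. Since $\int_0^\infty(\frac1{1+u}-\frac1{e^q+u})\,du=q$, we also have
\begin{equation}\label{eq:gint}
\int_0^\infty\frac{g_i}{c_i}\,d\tau=q_i-\hat q_i,\qquad\int_0^\infty\frac{|g_i|}{c_i}\,d\tau\le q_i+\hat q_i .
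\end{equation}

\subsection{Degrading the local antennas}
Fix $\cS$ satisfying (\ref{eq:small}). From now on, sums run over $i\in\cS$. Write $M_0=M_\cS$ and $\lambda_i=\lambda_i^\cS$, and use this $M_0$ in the definition of $\eta$. Note that $L\ge4$ and $\Lambda\le\varphi/140$.

Let $\tau_1=3\varphi/4$. Define $\theta(\tau)$ to be $1$ on $[0,\tau_1]$, to decrease linearly to $0$ on $[\tau_1,\tau_1+2\varphi/5]$, and to be $0$ afterwards. Put
\[
\Theta(\tau)=\int_0^\tau\theta,\qquad a(\tau)=\tau-\Theta(\tau),\qquad M=e^{\Theta}M_0,\qquad m_i=h_iMh_i^* .
\]
Then $\Theta(\infty)=19\varphi/20$, $a'=1-\theta$ and $c_im_i=\lambda_ie^{-a}$. Define
\begin{equation}\label{eq:G}
G(\tau)=M^{-1}-I-\sum(1-c_i)h_i^*h_i ,
\end{equation}
so that $G(0)=G$.

The positive semidefinite matrix $M_0^{1/2}\big(\sum c_i(0)h_i^*h_i\big)M_0^{1/2}$ has trace $\sum\lambda_i\le\Lambda$. Therefore
\begin{equation}\label{eq:chh}
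\sum c_i(\tau)h_i^*h_i\preceq\Lambda e^{-\tau}M_0^{-1}.
\end{equation}
By (\ref{eq:phi}), $G\succeq\varphi M_0^{-1}$. It follows that
\[
G(\tau)=G-(1-e^{-\Theta})M_0^{-1}-\sum\big(c_i(0)-c_i(\tau)\big)h_i^*h_i\succeq\Big(\varphi-\frac{19\varphi}{20}-\Lambda\Big)M_0^{-1}\succ0 .
\]
We may thus introduce an observation $Z=G(\tau)X+W$ at level $G(\tau)$, with fresh noise $W$. Let
\[
\cF=\big(\bZ,(V_i,\bY_{i,\tau})_{i\in\cS}\big),\qquad\mathcal{I}(\tau)=\frac1nI(\bX;\cF|\bH).
\]
Then $\mathcal{I}(0)$ is the left side of (\ref{eq:tan}). Replace the agents' part of $\cF$ by the outputs $\bY_i$, and use (\ref{eq:norm}) with the Gaussian maximum entropy bound. This gives $\mathcal{I}(\tau)\le\E\ln\det(M^{-1}+\sum c_ih_i^*h_i)$, and so
\begin{equation}\label{eq:end}
\limsup_{\tau\to\infty}\big(\mathcal{I}(\tau)+t\Theta(\tau)\big)\le\E[f_\cS(q)].
\end{equation}

\subsection{The derivative along the path}
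For any variable $A$ write $\tilde A=A-\E[A|\cF]$. For $t$-vectors write $\langle A,A'\rangle=\Eb[A^*MA']$ and $\|A\|^2=\langle A,A\rangle$. Define
\[
\chi_i=(1-c_i)h_iX+b_i,\qquad\xi=X-W-\sum h_i^*b_i,\qquad\omega=\E[\xi|\cF],\qquad p=\sum h_i^*\tilde\chi_i .
\]
By (\ref{eq:G}), $M^{-1}X=\xi+Z+\sum h_i^*\chi_i$. Also $Y_i=\chi_i+c_ih_iX+\zeta_i$. Since $\E[\zeta_i|\bX,\cF]=0$, we get
\begin{equation}\label{eq:dec}
\tilde X=M(\tilde\xi+p),\qquad\tilde Y_i=\zeta_i+(\tilde\chi_i+c_ih_i\tilde X),
\end{equation}
and the two terms of $\tilde Y_i$ are orthogonal. From (\ref{eq:norm}), the independence of $\bX$ and $\bH$, and the variances of the $b_i$,
\begin{equation}\label{eq:mom}
\|\xi\|^2=t-\sum\Eb[m_ig_i],\qquad\langle h_i^*\chi_i,\xi\rangle=\Eb[m_ig_i].
\end{equation}

Write $n\mathcal{I}=I(\bX,\bY_\cS;\cF|\bH)-I(\bY_\cS;\cF|\bX,\bH)$ and apply Lemma \ref{lem:immse} to both terms, with $V_\cS$ as side information. Since $G'(\tau)=-\theta M^{-1}-\sum c_ih_i^*h_i$, for $\tau>0$ we obtain
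\begin{align*}
\mathcal{I}'&=\sum\Eb\Big[\frac{|\tilde Y_i|^2-|\zeta_i|^2}{c_i}-c_i|h_i\tilde X|^2\Big]-\theta\,\Eb[\tilde X^*M^{-1}\tilde X]\\
&=\sum\Eb\Big[\frac{|\tilde\chi_i|^2}{c_i}\Big]+(2-\theta)\|p\|^2+2a'\operatorname{Re}\langle p,\xi\rangle-\theta\|\tilde\xi\|^2 .
\end{align*}
The second line uses (\ref{eq:dec}) and $\langle p,\tilde\xi\rangle=\langle p,\xi\rangle$. Now use $\|\tilde\xi\|^2=\|\xi\|^2-\|\omega\|^2$ and (\ref{eq:mom}), and drop the term in $\|p\|^2$:
\begin{equation}\label{eq:der}
\mathcal{I}'+t\theta\ge\sum\Eb\Big[\frac{|\tilde\chi_i|^2}{c_i}+(2-\theta)m_ig_i\Big]+\theta\|\omega\|^2-2a'\operatorname{Re}\sum\langle h_i^*\E[\chi_i|\cF],\xi\rangle .
\end{equation}
The last term is absent for $\tau\le\tau_1$.

\subsection{The cross term}
For $\delta>0$ let $\delta'=\ln(1+\delta)$. Between the times $\tau$ and $\tau+\delta'$, the level $u_i$ grows by $\delta/c_i$. Put
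\[
N_i^+=\frac{c_i}{\delta}(Y_{i,\tau+\delta'}-Y_{i,\tau})-h_iX,\qquad s_i=1+\frac{c_i}\delta,\qquad T_i=h_iX+\frac{N_i^+}{s_i}.
\]
Then $N_i^+$ is $N_i$ plus independent noise, and it has variance $s_i$. The variables $Y_i-T_i=N_i-N_i^+/s_i$ are Gaussian and independent of each other and of $(\bX,\bZ,\bT)$, where $\bT=(\bT_i)_{i\in\cS}$. Consequently
\begin{equation}\label{eq:markov}
(\bX,\bZ)\;-\;\bT\;-\;(V_i,\bY_{i,\tau})_{i\in\cS}
\end{equation}
is a Markov chain.

Let $b_i^+$, $\zeta_i^+$ and $B_i^+$ be the values of $b_i$, $\zeta_i$ and $B_i$ at time $\tau+\delta'$. By sufficiency and the independence just noted, $h_iX+b_i^+=\E[Y_i|\bT_i,V_i,\bY_{i,\tau}]$. Define
\begin{align*}
\chi_i^+&=(1-c_i)h_iX+(1+\delta)b_i^+-\delta N_i^+\\
&=(1+\delta)(h_iX+b_i^+)-(\delta+c_i)T_i .
\end{align*}
The second form shows two things. First, $\chi_i^+$ is a function of $(\cF,\bT)$. Second,
\begin{equation}\label{eq:chiT}
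\E[\chi_i^+|\bX,\bZ,\bT]=(1-c_i)T_i .
\end{equation}

Let $\Delta_i=\chi_i^+-\chi_i$. The first form gives
\[
\Delta_i+(1+\delta)\zeta_i^+=\zeta_i-\delta(N_i^+-N_i).
\]
On each side the two terms are orthogonal. With $\Gamma_i=g_i/c_i^2$, this yields in every slot
\begin{equation}\label{eq:Delta}
\E[|\Delta_i|^2|\bH]=B_i+\delta c_i-(1+\delta)^2B_i^+=c_i^2\big(\Gamma_i(\tau)-\Gamma_i(\tau+\delta')\big).
\end{equation}
Since $\delta>0$ is arbitrary, $\Gamma_i$ is nonincreasing. From now on we fix
\[
\delta=\frac{\varphi}{5rL}.
\]

Put $\xi^+=X-W-\sum h_i^*N_i^+$ and $e=\E[\xi^+|\bZ,\bT]$. We claim that
\begin{equation}\label{eq:cross}
\langle h_i^*\E[\chi_i|\cF],\xi\rangle=-\langle h_i^*(\tilde\chi_i+\Delta_i),e\rangle .
\end{equation}
The difference $\xi^+-\xi$ has zero mean given $(\bX,\cF)$, so $\xi$ may be replaced by $\xi^+$ on the left. Next, $\xi^+$ is a function of $(\bX,\bZ,\bT)$. By (\ref{eq:chiT}) and (\ref{eq:norm}),
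\[
\langle h_i^*\chi_i^+,\xi^+\rangle=\langle(1-c_i)h_i^*T_i,\xi^+\rangle=\Eb[(1-c_i)(m_i-m_i)]=0 .
\]
Here one $m_i$ comes from $X$ and the other from $N_i^+$. Finally, $\E[\chi_i|\cF]-\chi_i^+=-(\tilde\chi_i+\Delta_i)$ is a function of $(\cF,\bT)$, and $\E[\xi^+|\cF,\bT]=e$ by (\ref{eq:markov}). This proves (\ref{eq:cross}).

\subsection{Integration along the path}
Define $w_i=\lambda_ic_i(1-e^{-a})$. We have $|h_iMe|^2\le m_i\,e^*Me$. For $\tau>\tau_1$, the inequality between the arithmetic and geometric means gives
\begin{align*}
2a'|\tilde\chi_i|\,|h_iMe|&\le\frac{|\tilde\chi_i|^2}{c_i}+a'^2\lambda_ie^{-a}\,e^*Me,\\
2a'|\Delta_i|\,|h_iMe|&\le\frac{w_i|\Delta_i|^2}{\delta c_i^2}+\frac{\delta a'^2}{e^a-1}\,e^*Me .
\end{align*}
(In exponents, $e$ is the base of the logarithm.) Differentiating $w_i$ shows that $(2-\theta)m_ig_i=\lambda_ig_i/c_i+w_i'\Gamma_i$. Inserting these facts, (\ref{eq:Delta}) and (\ref{eq:cross}) into (\ref{eq:der}), we get
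\begin{equation}\label{eq:der2}
\mathcal{I}'+t\theta\ge\sum\Eb\Big[\frac{\lambda_ig_i}{c_i}+w_i'\Gamma_i-\frac{w_i}{\delta}\big(\Gamma_i(\tau)-\Gamma_i(\tau+\delta')\big)\Big]+\theta\|\omega\|^2-\kappa\|e\|^2 .
\end{equation}
Here $\kappa(\tau)=0$ for $\tau\le\tau_1$, and otherwise
\[
\kappa=a'^2\Big(\Lambda e^{-a}+\frac{r\delta}{e^a-1}\Big).
\]
Both $w_i$ and $|w_i'|$ are at most $\lambda_ic_i$. By (\ref{eq:gint}), each term inside $\Eb$ is therefore absolutely integrable, jointly in $\tau$ and $\bH$.

Let $\nu_i=-d\Gamma_i$, a positive measure. Since $w_i(0)=w_i(\infty)=0$, Fubini's theorem gives $\int w_i'\Gamma_i\,d\tau=\int w_i\,d\nu_i$. Since $e^\tau w_i(\tau)$ is nondecreasing,
\[
\int_0^\infty w_i(\tau)\big(\Gamma_i(\tau)-\Gamma_i(\tau+\delta')\big)d\tau=\int\Big(\int_{(\sigma-\delta')^+}^{\sigma}w_i\,d\tau\Big)\nu_i(d\sigma)\le(e^{\delta'}-1)\int w_i\,d\nu_i .
\]
As $e^{\delta'}-1=\delta$, the terms of (\ref{eq:der2}) that contain $\Gamma_i$ have a nonnegative total integral. Integrating (\ref{eq:der2}) and using (\ref{eq:gint}) and (\ref{eq:end}),
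\[
\mathcal{I}(0)\le\Eb\Big[f_\cS(q)+\sum\lambda_i(\hat q_i-q_i)\Big]-\int_0^\infty\theta\|\omega\|^2d\tau+\int_0^\infty\kappa\|e\|^2d\tau .
\]
It remains to show that the last integral is at most the one before it.

\subsection{Comparing the two integrals}
Define
\[
K_*=e^{-\tau_1}\big(1+\Lambda(1+1/\delta)\big)M_0^{-1}-I,\qquad\eta_*=\eta(K_*)<\infty .
\]

\emph{Upper bound on $\|e\|^2$.} The statistic $Z+\sum s_ih_i^*T_i$ is sufficient for $(Z,T)$. It is an observation of $X$ with noise $X-\xi^+$, at level
\[
K^+=G(\tau)+\sum s_ih_i^*h_i=M^{-1}-I+(1+1/\delta)\sum c_ih_i^*h_i .
\]
Hence $\|e\|^2=e^\Theta\eta(K^+)$. For $\tau\ge\tau_1$, (\ref{eq:chh}) gives $0\preceq K^+\preceq K_*$. By Lemma \ref{lem:eta}, $\|e\|^2\le e^{19\varphi/20}\eta_*$.

On the interval where $\theta$ is linear, $a'^2/a=5/\varphi$, so this interval contributes at most $2$ to $\int a'^2/(e^a-1)\,d\tau$. At its end $a=\varphi/5$. The rest contributes $-\ln(1-e^{-\varphi/5})\le\ln(5/\varphi)+\varphi/10$. The total is at most $L$. Also $\int a'^2e^{-a}d\tau\le1$. Therefore
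\begin{equation}\label{eq:err}
\int_0^\infty\kappa\|e\|^2d\tau\le(\Lambda+r\delta L)e^{19\varphi/20}\eta_*\le0.2072\,\varphi\,e^{0.95\varphi}\eta_* .
\end{equation}

\emph{Lower bound on $\|\omega\|^2$.} Drop the messages $V_i$ from $\cF$. Given $(\bX,\bZ,(\bY_{i,\tau})_{i\in\cS})$, the mean of $b_i$ is $(u_iN_i+\beta_i(u_i))/(1+u_i)$. Under the same conditioning, the mean of $\xi$ is thus $X$ minus the noise in $Z+\sum h_i^*Y_{i,\tau}/(1+u_i)$. This statistic is an observation of $X$ at level
\[
K^-=G(\tau)+\sum\frac{u_i}{1+u_i}h_i^*h_i=M^{-1}-I-\sum\Big(\frac1{1+u_i}-c_i\Big)h_i^*h_i .
\]
By Jensen's inequality, $\|\omega\|^2\ge e^\Theta\eta(K^-)$.

We have $\frac1{1+u_i}-c_i\le\frac1{u_i}-c_i=\frac{c_i}{e^\tau-1}\le\frac{c_i}\tau$. For $0<\tau\le\tau_1$, (\ref{eq:chh}) then gives
\[
K^-\succeq e^{-\tau}(1-\Lambda/\tau)M_0^{-1}-I .
\]
For $\tau\in[\varphi/10,\varphi/2]$,
\[
e^{\tau_1-\tau}\Big(1-\frac\Lambda\tau\Big)\ge1+\frac\varphi4-\frac{12.5\Lambda}\varphi\ge1+\Lambda\Big(1+\frac1\delta\Big).
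\]
The last step holds because $rL\ge4$ implies $\Lambda(13.5+5rL)/\varphi\le8.375\,\varphi/35<\varphi/4$. So $K^-\succeq K_*$ on this interval, and by Lemma \ref{lem:eta},
\begin{equation}\label{eq:pen}
\int_0^\infty\theta\|\omega\|^2d\tau\ge\eta_*\int_{\varphi/10}^{\varphi/2}e^\tau d\tau\ge0.4\,\varphi\,e^{0.3\varphi}\eta_* .
\end{equation}
Since $0.2072\,e^{0.65}<0.4$, the right side of (\ref{eq:pen}) is at least that of (\ref{eq:err}). This proves (\ref{eq:tan}). \hfill$\square$

\section{Proof of Lemma \ref{lem:dual}}\label{app:dual}
Let $D(\mu)=\sup_q\sum_\cS\mu_\cS R_\cS(q)$. The sum is affine in $\mu$, which ranges over a compact simplex, and it is concave in $q$ over a convex set. Fan's minimax theorem \cite{Fan} therefore gives $\min_\mu D(\mu)=R_{CEO}$. The function $D$ is finite, convex and lower semicontinuous. Choose $\epsilon'\in(0,1)$ so small that $\epsilon'/(1-\epsilon')\le\min_i\rho_ie^{-C_i}$, and so that the minimum of $D$ over $\mathcal{P}=\{\mu:\mu_\emptyset\ge\epsilon'\}$ is at most $R_{CEO}+\epsilon$.

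For $\mu\in\mathcal{P}$ every $\pi_i$ is at least $\epsilon'$. The supremum in $D(\mu)$ is then attained by maximizing $\sum_\cS\mu_\cS f_\cS(q)-\sum_i\pi_iq_i$ separately for each $H$. The maximizer of least norm is bounded and measurable, and its first-order conditions are item 2.

For $\cS\ni i$, the matrix inversion lemma gives $h_iM_\cS h_i^*\le\rho_i/(1+(1-e^{-q_i})\rho_i)$. Together with the equality in item 2, this shows that the maximizer satisfies
\begin{equation}\label{eq:kkt}
q_i+\ln\big(1+(1-e^{-q_i})\rho_i\big)\le\ln\max\Big\{1,\frac{\rho_i(1-\pi_i)}{\pi_i}\Big\}.
\end{equation}
(The inequality is trivial where $q_i=0$.)

Now let $\mu$ minimize $D$ over $\mathcal{P}$, and let $q$ be its maximizer. Items 1 and 2 hold. We claim that
\begin{equation}\label{eq:pi}
\rho_i(1-\pi_i)/\pi_i\ge e^{C_i}.
\end{equation}
Suppose not. Then $\pi_i>\epsilon'$, so we can move a small mass from some $\cS\not\ni i$ to $\cS\cup\{i\}$ and stay in $\mathcal{P}$. The new vector $\mu'$ still violates (\ref{eq:pi}). Let $q'$ be its maximizer. By (\ref{eq:kkt}) for $\mu'$, and since $C_i>0$,
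\[
R_{\cS\cup\{i\}}(q')-R_\cS(q')\le\E\big[q_i'+\ln\big(1+(1-e^{-q_i'})\rho_i\big)\big]-C_i<0 .
\]
Hence $D(\mu')<\sum_\cS\mu_\cS R_\cS(q')\le D(\mu)$, a contradiction.

Finally, (\ref{eq:phi}) implies $M_\cS\preceq(I+G)^{-1}\preceq M_{\cS'}/\varphi$ for any two sets. So $\varphi\lambda_i^\cS\le\lambda_i^{\cS'}$ whenever both contain $i$. Summing over $\cS'\ni i$ with the weights $\mu_{\cS'}$ and using item 2 gives $(1-\pi_i)\varphi\lambda_i^\cS\le\pi_i$. With (\ref{eq:pi}), this is item 3. \hfill$\square$

\begin{thebibliography}{18}
\bibitem{SSS} A. Sanderovich, S. Shamai, and Y. Steinberg, ``Distributed MIMO receiver: Achievable rates and upper bounds,'' \emph{IEEE Trans. Inf. Theory}, vol. 55, no. 10, 2009. Statement numbers follow the arXiv version of October 2007.
\bibitem{SSSK} A. Sanderovich, S. Shamai, Y. Steinberg, and G. Kramer, ``Communication via decentralized processing,'' \emph{IEEE Trans. Inf. Theory}, vol. 54, no. 7, 2008.
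\bibitem{AZCS} I. Estella Aguerri, A. Zaidi, G. Caire, and S. Shamai, ``On the capacity of cloud radio access networks with oblivious relaying,'' \emph{IEEE Trans. Inf. Theory}, vol. 65, no. 7, 2019.
\bibitem{ZAS} A. Zaidi, I. Estella Aguerri, and S. Shamai, ``On the information bottleneck problems: Models, connections, applications and information theoretic views,'' arXiv:2002.00008, 2020.
\bibitem{CEG} T. M. Cover and A. El Gamal, ``Capacity theorems for the relay channel,'' \emph{IEEE Trans. Inf. Theory}, vol. 25, no. 5, 1979.
\bibitem{Cover} T. M. Cover, ``The capacity of the relay channel,'' in \emph{Open Problems in Communication and Computation}. Springer, 1987.
\bibitem{WBO} X. Wu, L. P. Barnes, and A. \"Ozg\"ur, ``\,`The capacity of the relay channel': Solution to Cover's problem in the Gaussian case,'' \emph{IEEE Trans. Inf. Theory}, vol. 65, no. 1, 2019.
\bibitem{BWO} Y. Bai, X. Wu, and A. \"Ozg\"ur, ``Information constrained optimal transport: From Talagrand, to Marton, to Cover,'' \emph{IEEE Trans. Inf. Theory}, vol. 69, no. 4, 2023.
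\bibitem{EGN} A. El Gamal, A. Gohari, and C. Nair, ``A strengthened cutset upper bound on the capacity of the relay channel and applications,'' arXiv:2101.11139, 2021.
\bibitem{WOPS} X. Wu, A. \"Ozg\"ur, M. Peleg, and S. Shamai, ``New upper bounds on the capacity of primitive diamond relay channels,'' in \emph{Proc. IEEE Inf. Theory Workshop}, 2019.
\bibitem{GLL} D. G\"und\"uz, Y. Liu, and Y. Liu, ``An improved upper bound on the capacity of the primitive diamond relay channel,'' arXiv:2610.12034, 2026.
\bibitem{Kim} Y.-H. Kim, ``Capacity of a class of deterministic relay channels,'' \emph{IEEE Trans. Inf. Theory}, vol. 54, no. 3, 2008.
\bibitem{ARY} M. Aleksic, P. Razaghi, and W. Yu, ``Capacity of a class of modulo-sum relay channels,'' \emph{IEEE Trans. Inf. Theory}, vol. 55, no. 3, 2009.
\bibitem{GSV} D. Guo, S. Shamai, and S. Verd\'u, ``Mutual information and minimum mean-square error in Gaussian channels,'' \emph{IEEE Trans. Inf. Theory}, vol. 51, no. 4, 2005.
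\bibitem{PV} D. P. Palomar and S. Verd\'u, ``Gradient of mutual information in linear vector Gaussian channels,'' \emph{IEEE Trans. Inf. Theory}, vol. 52, no. 1, 2006.
\bibitem{Eldan} R. Eldan, ``Thin shell implies spectral gap up to polylog via a stochastic localization scheme,'' \emph{Geom. Funct. Anal.}, vol. 23, 2013.
\bibitem{GWSV} D. Guo, Y. Wu, S. Shamai, and S. Verd\'u, ``Estimation in Gaussian noise: Properties of the minimum mean-square error,'' \emph{IEEE Trans. Inf. Theory}, vol. 57, no. 4, 2011.
\bibitem{Fan} K. Fan, ``Minimax theorems,'' \emph{Proc. Natl. Acad. Sci. USA}, vol. 39, 1953.
\end{thebibliography}
\end{document}
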